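# Non-collapsed Einstein manifolds with unbounded Betti numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $\ell=3,4,5$ and every $k\ge1$, we construct a positive Einstein metric on the connected sum of $k$ copies of $S^\ell\times S^\ell$. With the Einstein constant fixed, the volumes are bounded below independently of $k$. Thus the Cheeger–Naber finiteness theorem fails for closed Einstein manifolds in dimension $6$ and in every dimension at least $8$.

## 1. Results

Cheeger and Naber [CN] proved that closed four-manifolds with bounded Ricci curvature, bounded diameter and volume at least $v>0$ have finitely many diffeomorphism types. The same holds in dimension $n$ if $\int|\mathrm{Rm}|^{n/2}$ is also bounded [AC]. We show that this extra hypothesis cannot be removed, even for closed Einstein manifolds of positive scalar curvature.

**Theorem A.** *Let $\ell\in\{3,4,5\}$. There is $v>0$ such that, for every $k\geq1$, the manifold $\#_k(S^\ell\times S^\ell)$ has a smooth metric with $\mathrm{Ric}=(2\ell-1)g$ and $\mathrm{Vol}\ge v$.*

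**Corollary B.** *Let $n=6$ or $n\ge8$. There are closed simply connected $n$-manifolds with $\mathrm{Ric}=(n-1)g$, $\mathrm{diam}\le\pi$, $\mathrm{Vol}\ge v(n)>0$ and arbitrarily large third Betti number.*

**Previous results.**

- Sha and Yang [SY] constructed metrics of positive Ricci curvature on these connected sums. Perelman [P] obtained positive Ricci curvature with volume bounded below and unbounded Betti numbers. These metrics are not Einstein.
- Böhm [Bö] constructed non-collapsed, non-compact sequences of Einstein metrics on fixed spheres and products of spheres in dimensions $5$ to $9$.
- Infinitely many topological types of positive Einstein manifolds occur among torus bundles [WZ] and Sasaki–Einstein manifolds [BG], without a uniform volume bound.
- In 2026, Ozuch, Li–Sun and Broder–Lafuente [E1, E2, E3] constructed positive Einstein metrics on $\#_k(S^2\times S^2)$; see also [E4]. Other toric four-manifolds are treated in [E1, E2]. By [CN], the volumes of these metrics tend to zero as $k\to\infty$.
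- As I recall, [CN] mentions Calabi–Yau examples of Hein and Naber with unbounded $b_3$. As far as I know, these are not closed manifolds.

To my knowledge, both the existence statement in Theorem A for $k\ge2$ and Corollary B are new. I do not settle Corollary B for $n=5,7$, or Theorem A for $\ell\ge6$.

**Method.** The argument shares a feature with Lee's paper [L]: on a slice for the gauge group, the second variation of an Einstein–Hilbert type functional is Fredholm, and its sign governs the nonlinear problem. Here the Fredholm property gives a degree. The linear *instability* of the Ricci-flat cone over $S^{\ell-1}\times S^{\ell-1}$ gives compactness. This instability also underlies Böhm's metrics.

Varying a cone angle and then taking a branched cover is the strategy used in dimension four in [E1]; see also [E3]. In our setting the orbits are curved and can pinch to cones. The main new ingredients are a maximum principle for one sectional curvature (Lemma 3) and a preserved monotonicity property that rules out every singular cone (Sections 4 and 5).

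## 2. Cone metrics on the sphere

Put
$$p=\ell-1,\qquad m=2p,\qquad n=m+2,\qquad \Lambda=m+1,\qquad r_*^2=\frac{p-1}{m-1}.$$

Let $(S^n,g_0)$ be the unit sphere in $\mathbb R^{p+1}\times\mathbb R^{p+1}\times\mathbb R$. "Invariant" means invariant under $O(p+1)\times O(p+1)$, the exchange of the first two factors, and reflection of the last.

The fixed set of $O(p)\times O(p)$ is a round two-sphere $(\hat\Sigma,h_0)$ with coordinates $x_1,x_2,x_3$. The orbit space of $O(p+1)\times O(p+1)$ is the bigon $\Sigma=\{x_1,x_2\ge0\}$. Let $O$ be its centre and $\Sigma'=\operatorname{int}\Sigma\setminus\{O\}$. Let $M^\circ$ be $S^n$ minus the orbit over $O$.

Choose a conformal coordinate $z=x+iy$ from $\operatorname{int}\Sigma$ onto the unit disc $\mathbb D$, with $z(O)=0$ and
$$\Sigma_+:=\{0<x_1<x_2\}=\{x>0\}.$$
The two involutions act by $x\mapsto-x$ and $y\mapsto-y$. We call $\{x=0\}$ the *diagonal*.

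An invariant metric has the form
$$g=h+a^2g_{S^p}+b^2g_{S^p}.$$
It is smooth along the singular orbits exactly when:

- $h$ extends smoothly to $\hat\Sigma$ by reflection;
- $a$ extends smoothly, odd in $x_1$ and even in $x_2$, with $a>0$ for $x_1>0$ and $|\nabla a|=1$ on $\{x_1=0\}$;
- the corresponding conditions hold for $b$.

These conditions do not depend on the dimensions of the spheres.

Fix $\alpha,\beta_0\in(0,1)$ and put $\delta=\beta_0/2$. Near $O$, write $f\in C^{j,\alpha}_\gamma$ if $|z|^{-\gamma}f$ is bounded in $C^{j,\alpha}$ for the cylindrical metric $|dz|^2/|z|^2$.

**Definition.** A *solution* with parameter $\beta\in[\beta_0,1]$ is a smooth invariant metric on $M^\circ$ with $\mathrm{Ric}=\Lambda g$ and
$$h=e^{2w}|z|^{2\beta-2}|dz|^2,\qquad w,\ \log a,\ \log b\in\mathbb R\oplus C^{3,\alpha}_\delta\ \text{ near }O.$$
Solutions *converge* if $\beta$ converges and the metrics converge in these norms and in $C^{3,\alpha}_{\rm loc}(M^\circ)$.

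Unless indicated otherwise, derivatives and norms refer to $h$. Its Gauss curvature is $K$, and $\Delta_z$ is the flat Laplacian. Define $r,V,s,\rho,q,L$ by
$$a=re^{-V},\quad b=re^{V},\quad s=\log r,\quad\rho=r^m,\quad q=\frac{1-K}{m},\quad L=\Delta+m\nabla s\cdot\nabla .$$
Thus $L$ is the Laplacian of $g$ on functions on $\Sigma$. Put $A=d\log a$ and $B=d\log b$. The curvature of $g$ consists of $K$ and
$$P=-\frac{\nabla^2a}{a},\quad Q=-\frac{\nabla^2b}{b},\quad \kappa_a=\frac{1-|\nabla a|^2}{a^2},\quad\kappa_b=\frac{1-|\nabla b|^2}{b^2},\quad -\mu=-\langle A,B\rangle .$$
The Einstein equations are
$$p(P+Q)=(\Lambda-K)h,\qquad \operatorname{tr}P+(p-1)\kappa_a-p\mu=\Lambda=\operatorname{tr}Q+(p-1)\kappa_b-p\mu. \tag{1}$$
Equivalently,
$$Ls=(p-1)r^{-2}\cosh2V-\Lambda,\qquad LV=-F,\quad F:=(p-1)r^{-2}\sinh 2V, \tag{2}$$
$$r^{-1}\nabla^2r=\nabla^2s+ds^2=-(1+q)h-dV^2. \tag{3}$$
Tracing (3) and using (2) gives
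$$2q=(m-1)(1+|\nabla s|^2)-|\nabla V|^2-(p-1)r^{-2}\cosh2V. \tag{4}$$
We also use the weighted Bochner formula
$$L\langle\nabla f_1,\nabla f_2\rangle=2\langle\nabla^2f_1,\nabla^2f_2\rangle+\langle\nabla f_1,\nabla Lf_2\rangle+\langle\nabla f_2,\nabla Lf_1\rangle+2R(\nabla f_1,\nabla f_2), \tag{5}$$
where $R=Kh-m\nabla^2s=\Lambda h+m(ds^2+dV^2)=\Lambda h+p(A^2+B^2)$.

**Lemma 1.** *Every solution has the following properties.*

1. *$V-\lambda x\in C^{2,\alpha}_{1+\varepsilon}$ for a constant $\lambda$ and some $\varepsilon=\varepsilon(\delta)>0$. The bounds are uniform along convergent sequences.*
2. *$|\nabla r|\to0$ at $O$. If $\beta<1$, then also $|\nabla V|\to0$ at $O$.*
3. *If $\beta=1/N$ with $N\in\mathbb N$, the pullback under $z=\zeta^N$ is smooth across $\zeta=0$.*

*Proof.* By Fourier expansion, a bounded function $f$ with $\Delta_zf\in C^{0,\alpha}_{\gamma-2}$, where $\gamma>0$ is not an integer, is a harmonic polynomial plus an element of $C^{2,\alpha}_\gamma$.

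The function $V$ is odd in $x$. If $V\in C^{2,\alpha}_\gamma$, then (2) gives $\Delta_zV\in C^{0,\alpha}_{\gamma+\delta-2}$. Iterating from $\gamma=\delta$ proves item 1. In particular $|\nabla V|=O(|z|^{1-\beta})$.

Next, $\Delta\rho=m\rho\,Ls$, so $\Delta_z\rho\in C^{0,\alpha}_{2\beta-2}$. Since $\rho$ is even, $\rho-\rho(O)\in C^{2,\alpha}_\gamma$ for every $\gamma<2\beta$. Taking $\gamma>\beta$ proves item 2.

For item 3, $h$ pulls back to $N^2e^{2w}|d\zeta|^2$. The equations for $\rho$ and $V$ hold weakly across $0$, as does $-\Delta_\zeta w=N^2Ke^{2w}$, with $K$ given by (4). They give successively $\rho,V,w\in C^{1,\alpha}$, and then smoothness. ∎

## 3. Two maximum principles

**Lemma 2.** *Every solution satisfies $\kappa_a,\kappa_b\ge1$. In particular $a,b,|\nabla a|,|\nabla b|\le1$. If $K\equiv1$, then $\beta=1$ and $g=g_0$.*

*Proof.* We have $\nabla A=-P-A^2$, $L\log a=(p-1)a^{-2}-\Lambda$ and $\kappa_a=a^{-2}-|A|^2$. Hence
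$$d\kappa_a=2(P-\kappa_a)A, \tag{6}$$
and (5) gives
$$\tfrac12L\kappa_a+\langle A,d\kappa_a\rangle=\Lambda\kappa_a-|P|^2-(p-1)\kappa_a^2-p\mu^2\le\Lambda(\kappa_a-1). \tag{7}$$
The inequality is Cauchy–Schwarz applied to the $2+(p-1)+p=\Lambda$ terms of the trace equation in (1). Equality forces $P=h$, $\kappa_a=1$ and $\mu=-1$.

The operator $L+2A\cdot\nabla$ is the Laplacian of the smooth metric $h+a^2g_{S^{p+2}}+b^2g_{S^p}$. So the strong maximum principle also applies at edges and corners.

By (7), a minimum of $\kappa_a$ below $1$ could therefore occur only at $O$, with $\beta<1$. There $\kappa_a$ is continuous by Lemma 1, and $\operatorname{div}(a^2\rho\nabla\kappa_a)<0$ on a punctured neighbourhood. In two dimensions a puncture is removable for bounded supersolutions, so this is impossible too. The same argument applies to $\kappa_b$.

At a corner, isotropy gives $p\kappa_a+(p+1)K=\Lambda$. If $K\equiv1$, then $\kappa_a=1$ there, hence everywhere, and equality holds in (7). Since $\mu=-1$, Lemma 1 forces $\beta=1$.

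Now $h$ is a curvature-one metric on $\hat\Sigma$, conformal to $h_0$ and invariant under the three coordinate reflections. So $h=h_0$. Finally, $\nabla^2a=-ah$ gives $a=x_1$, and likewise $b=x_2$. ∎

The next lemma is the key curvature estimate.

**Lemma 3.** *Suppose that $dV\ne0$ on $\Sigma'$ and $\lambda\neq0$.*

1. *If $\beta=1$, then $g=g_0$.*
2. *If $\beta<1$ and $r(O)\ge r_*$, then $K\le1$ and $r(O)>r_*$.*

*Proof.* Put $T=\nabla^2V+ds\otimes dV+dV\otimes ds$, so that
$$P=(1+q)h+T,\qquad Q=(1+q)h-T.$$
For a symmetric tensor write $T^*=(\operatorname{tr}T)h-T$. On a surface, $\operatorname{div}(\nabla^2f)^*=-K\,df$. Apply this to $a$ and $b$, and use $1+q-K=(m+1)q$:
$$dq+\operatorname{div}T^*+(m+1)qA+T^*A=0,$$
$$dq-\operatorname{div}T^*+(m+1)qB-T^*B=0.$$
With $G=r^{m+1}q$, their sum and difference read
$$dG=r^{m+1}\,T^*dV,\qquad \operatorname{div}T^*=(m+1)q\,dV-T^*ds .$$
Since $\langle T^*,T\rangle=2\det T$, it follows that
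$$\operatorname{div}(T^*dV)=(m+1)q|\nabla V|^2-3T^*(\nabla s,\nabla V)+2\det T .$$
At a critical point of $G$ where $dV\neq0$, we have $T^*dV=0$, and so $\det T=0$. At such a point,
$$\Delta G=(m+1)|\nabla V|^2\,G.$$
Thus $G$ has no positive maximum or negative minimum in $\Sigma'$. It vanishes on $\partial\Sigma$, because $K$ is smooth there.

If $\beta=1$, the argument also applies at $O$. Then $G\equiv0$, and Lemma 2 gives $g=g_0$.

If $\beta<1$, then Lemma 1 and (4) show that $G$ is continuous at $O$, with
$$2q(O)=m-1-(p-1)r(O)^{-2}\ge0 .$$
So $G\ge0$, which means $K\le1$. If $r(O)=r_*$, then $G\equiv0$, contradicting Lemma 2. ∎

**Lemma 4.** *Suppose that $K\le1$. Then, with $C=C(p)$:*

1. *$\nabla^2r\le-rh$. The function $r$ has its maximum at $O$ and no critical point in $\Sigma'$. Every point is within distance $\pi/2$ of $O$.*
2. *On the diagonal, $r\ge\frac2\pi r(O)\operatorname{dist}(\cdot,\text{corners})$.*
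3. *$|K|\le Cr^{-2}$ and $\int_\Sigma|\nabla\rho|^2\le C$.*

*Proof.* The Hessian bound follows from (3).

Join a point of $\Sigma'$ to the nearest of the four copies of $O$ in $\hat\Sigma$ by a shortest path. It cannot cross an edge, since reflection would produce a broken shortest path. Along it, $r>0$ and $r''\le-r$, with $r'=0$ at $O$. This proves item 1. The same inequality along the two geodesic halves of the diagonal proves item 2.

By (1) and Lemma 2, $2\le2(1+q)\le\Lambda+p\mu\le\Lambda+pr^{-2}$, which bounds $K$.

Along the edge $\{a=0\}$, the tangential Einstein equation is $(p+1)K-pb''/b=\Lambda$. So $b''\le-b$, and the edge has length at most $\pi$. The same holds for the other edge.

Concavity gives $\operatorname{div}(-\nabla r/|\nabla r|)\ge0$. By the divergence theorem, each level curve of $r$ has length at most $|\partial\Sigma|\le2\pi$. Since $\rho\le1$ and $|\nabla\rho|\le m$, the coarea formula bounds $\int|\nabla\rho|^2$. ∎

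## 4. An open and closed class of solutions

Put $X=\langle\nabla s,\nabla V\rangle=\frac14(|B|^2-|A|^2)$. Call a solution *admissible* if
$$K\le1,\qquad r(O)\ge r_*,\qquad V\ge0\ \text{ and }\ X\le0\ \text{ on }\Sigma_+ .$$
These conditions are closed. The round metric is admissible, since it has $r(O)^2=1/2$ and $4X=x_2^{-2}-x_1^{-2}$.

**Lemma 5.** *An admissible solution satisfies:*

- *$V>0$ and $X<0$ on $\Sigma_+$;*
- *$\partial_xV>0$ and $\partial_xX<0$ on the diagonal in $\Sigma'$;*
- *$\lambda>0$ and $r(O)>r_*$.*

*The only admissible solution with $\beta=1$ is $g_0$.*

*Proof.* On $\Sigma_+$ we have $LV\le0$, and $V\to\infty$ at the edge. The strong maximum principle and Hopf's lemma give the claims about $V$ away from $O$.

Near $O$, take $0<\gamma<\delta$ and $\varphi=x(1+|z|^\gamma)$. Then $\Delta_z\varphi=\gamma(\gamma+2)x|z|^{\gamma-2}$. Since $s$ is even in $x$, we have $\nabla_zs\cdot\nabla_z\varphi=O(x|z|^{\delta-2})$. So $L\varphi\ge0$ on a small half-disc. Comparison gives $V\ge c\varphi$ there, and hence $\lambda>0$.

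For $X$, write $\equiv$ for equality up to terms that are $O(|X|+|\nabla X|)$ locally in $\Sigma'$. Differentiating $X$ along $\nabla s$ and using (3) gives $\nabla^2V(\nabla s,\nabla s)\equiv0$. By Lemma 4, $\nabla s\ne0$. In an orthonormal frame whose first vector is parallel to $\nabla s$, we therefore find
$$\nabla^2V(\nabla V,\nabla V)\equiv|\nabla V|^2\Delta V,\qquad \Delta V\equiv-F.$$
By (2) and (3), the four terms on the right of (5) are then congruent to
$$2(1+q+|\nabla V|^2)F,\qquad 2|\nabla s|^2F,\qquad 2|\nabla V|^2F,\qquad 0 .$$
Thus
$$LX\equiv2F\,(1+q+|\nabla s|^2+2|\nabla V|^2).$$
The right side is positive on $\Sigma_+$. The strong maximum principle and Hopf's lemma give the claims about $X$.

In particular $dV\neq0$ on $\Sigma'$, and Lemma 3 gives the remaining claims. ∎

**Proposition 6.** *Admissibility is an open condition on solutions.*

*Proof.* Let solutions $g_j$ converge to an admissible $g$, and take $j$ large.

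The functions $b^2-a^2$ and $b^2|\nabla a|^2-a^2|\nabla b|^2=-4a^2b^2X$ are smooth on $\hat\Sigma$ away from the copies of $O$. They vanish on $\{x_1=\pm x_2\}$, so they are divisible by $x_2^2-x_1^2$.

For $g$, both quotients are positive on $\Sigma\setminus\{O\}$. This follows from Lemma 5 in the interior, and from the smoothness conditions at edges and corners. The quotients converge locally uniformly. Hence, outside any fixed neighbourhood of $O$, the inequalities of Lemma 5 for $V$ and $X$ hold for $g_j$.

Near $O$, Lemma 1 gives $\partial_xV_j\ge c>0$. So $V_j>0$ on $\Sigma_+$ and $dV_j$ has no zeros. Also $r_j(O)>r_*$. Lemma 3 now gives $K_j\le1$.

It remains to prove $X_j\le0$ on a half-disc at $O$ of size independent of $j$. Drop the index and put $\xi=\nabla r$. By (3) and Lemmas 2 and 4, $-Ch\le\nabla^2r\le-ch$ near $O$. Since $|\nabla r|\to0$, the components of $\xi$ satisfy $|\xi^x|+|\xi^y|\le C|z|$. In particular $\xi(w)=O(|z|^\delta)$.

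For any conformal coordinates $t_1,t_2$ with $h=e^{2\phi}(dt_1^2+dt_2^2)$,
$$e^{-2\phi}\,\nabla^2r(\partial_1,\partial_1)=\partial_1\xi^1+\xi(\phi).$$
First take $t_1=\tau:=\log|z|$. This gives $\partial_\tau\xi^\tau+\beta\xi^\tau<0$ near $O$. As $\xi^\tau$ is bounded, integration from $\tau=-\infty$ gives $\xi^\tau<0$.

Next take $t_1=x$:
$$\partial_x\xi^x\le-c+(1-\beta)\xi^\tau+O(|z|^\delta)\le-c/2 .$$
Since $\xi^x=0$ on the diagonal, $\xi^x\le-cx/2$ for $x>0$.

Lemma 1 and the oddness of $V$ give $|\partial_yV|\le Cx|z|^{\varepsilon-1}$. Therefore
$$rX=\xi^x\partial_xV+\xi^y\partial_yV\le-c'x+Cx|z|^\varepsilon<0$$
on a half-disc of uniform size. ∎

## 5. Compactness

Let $\mathcal C$ denote the Ricci-flat metric
$$d\eta^2+d\varrho^2+r_*^2\varrho^2(g_{S^p}+g_{S^p}),\qquad\eta\in\mathbb R,\ \varrho>0 .$$
It is the product of a line and the cone over $S^p\times S^p$.

**Lemma 7.** *Let $dt^2+t^2\big(d\theta^2+a(\theta)^2g_{S^p}+b(\theta)^2g_{S^p}\big)$ be Ricci-flat, with $\theta$ in a connected one-manifold $I$. Suppose that $ab\to0$ at every finite end of $I$, that $\kappa_a,\kappa_b\ge0$, and that $VV'r'\le0$. Then the metric is $\mathcal C$ or a full-measure open subset of flat $\mathbb R^n$.*

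*Proof.* We use the Einstein equations with $\Lambda=K=0$, evaluated at $t=1$. They give
$$r''+r=-rV'^2,\qquad (r^mV')'=-(p-1)r^{m-2}\sinh2V. \tag{8}$$
So $I$ is a bounded interval and $r$ has a unique critical point $\theta_0$. By hypothesis $|V|$ is minimal at $\theta_0$, and then (8) forces $V(\theta_0)=0$.

If $V'(\theta_0)=0$, then $V\equiv0$. The equations give $r=r_*\cos(\theta-\theta_0)$, which is $\mathcal C$.

Otherwise, we may assume $V'(\theta_0)>0$. Let $\theta_1$ be the right endpoint of $I$, and $J=(\theta_0,\theta_1)$. On $J$, the function $r^mV'$ is nonnegative and strictly decreasing. Hence $V'>0$ and $a'<0$ there.

The tensor $P=-Q$ has only a $\theta\theta$ component, $P_\theta$. By (1),
$$P_\theta=-\tfrac{p-1}{2}(\kappa_a-\kappa_b),\qquad 2p\mu=(p-1)(\kappa_a+\kappa_b). \tag{9}$$
So (6) and its analogue for $b$ form a linear homogeneous ODE system for $(\kappa_a,\kappa_b)$. At $\theta_0$ we have $\kappa_a=\kappa_b$. If this value is zero, all curvatures vanish. Then $ta$ and $tb$ are Cartesian coordinates on a quadrant, and we obtain $\mathbb R^n$.

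Suppose the value is positive. Then $\kappa_a$ and $\kappa_b$ never vanish simultaneously. At any point of $[\theta_0,\theta_1)$ where they are equal,
$$(\kappa_a-\kappa_b)'=4\kappa_aV'>0.$$
Hence $\kappa_a>\kappa_b$ on $J$, and so $(a^2\kappa_a)'=2P_\theta\,aa'>0$. Using (9) and $\mu\le1/(ab)$,
$$0<c\le(p-1)a^2\kappa_a\le2p\,a/b\quad\text{on }J .$$
Thus $V$ is bounded on $J$.

Since $a$ is Lipschitz and $r$ is concave, $r$ is then comparable to $\theta_1-\theta$. Integrating (8) from $\theta$ to $\theta_1$ gives $V'\ge c/(\theta_1-\theta)$ near $\theta_1$. So $V$ is unbounded, a contradiction. ∎

We use the following results of Anderson, Cheeger–Colding and Cheeger–Naber [A, CC, CN]. Consider Einstein $n$-manifolds with bounded Einstein constants, in regions where balls of a fixed radius are relatively compact and have volume bounded below. A subsequence converges in the pointed Gromov–Hausdorff sense, and:

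- Every tangent cone of the limit is a metric cone, and is again such a limit. If its unit ball has at least Euclidean volume, it is $\mathbb R^n$.
- The set of *regular* points, those with a tangent cone $\mathbb R^n$, is open. The convergence is smooth there.
- The remaining points form a set of Hausdorff dimension at most $n-4$.

**Proposition 8.** *The set of admissible solutions is compact.*

*Proof.* Consider a sequence of admissible solutions. We pass to subsequences freely.

**Step 1: estimates near $O$.** Let $f=e^{2w}|z|^{2\beta-2}$ be the area density. Then $-\Delta_zw=Kf\le f$.

Since $\Delta r\le-2r$ and a point has zero capacity,
$$2\int\varphi^2f\le\int|\nabla_z\varphi|^2\qquad\text{for }\varphi\in C_c^\infty(\mathbb D).$$
Logarithmic cutoffs show that $\int_\Omega f$ is uniformly small for small discs $\Omega$ in a fixed compact subset of $\mathbb D$.

On such a disc write $w=w_1+w_2$, where $-\Delta_zw_1=f$ and $w_1|_{\partial\Omega}=0$. Then $w_2\le w$ is subharmonic and $\int_\Omega e^{2w_2}\le\int_\Omega f$. So $w_2$ is bounded above on a smaller disc. The Brezis–Merle inequality [BM],
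$$\int_\Omega\exp\big(2\pi w_1/\|f\|_{L^1(\Omega)}\big)\le C,$$
then bounds $f$ in $L^\sigma$ there, for some $\sigma>1$. It follows that $w$ is locally uniformly bounded above in $\mathbb D$.

As $p\ge2$ and $a,b\le1$, equation (2) gives $|\Delta_z\rho|\le Cf$. So the functions $\rho$ are locally equicontinuous. Hence $r\ge r_*/2$ on a fixed disc about $O$, and $|K|\le C$ there by Lemma 4.

Locally, $w$ is subharmonic up to a bounded function. So either $w\to-\infty$ locally uniformly in $\mathbb D$, or $w$ is bounded in $L^1_{\rm loc}$.

In the first case, $\rho$ converges to a harmonic function with a positive maximum at $O$, hence to a positive constant. This is impossible, because $\rho$ is bounded in $H^1_0(\mathbb D)$ by Lemma 4.

Therefore $w$ is bounded near $O$. By Lemma 2, the flat Laplacians of $w$, $\log a$ and $\log b$ are then uniformly $O(|z|^{2\beta-2})$. Scaled elliptic estimates bound these functions in $\mathbb R\oplus C^{4,\alpha}_{\beta_0}$. They thus converge in $\mathbb R\oplus C^{3,\alpha}_\delta$ on a fixed disc $\{|z|\le2\epsilon_0\}$.

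**Step 2: the curvature is bounded outside $\{|z|<\epsilon_0\}$.** Step 1 gives a lower volume bound for balls centred over $\{|z|=\epsilon_0\}$. Local Bishop–Gromov comparison along shortest paths to $O$, which have length at most $\pi/2$, extends this bound to the whole region.

Suppose the curvature is unbounded along a sequence of points. Pass to a limit of fixed-size neighbourhoods of their orbits, and let $o$ be the limit point. The $1$-Lipschitz functions $a,b$ and the group action pass to the limit. We show that $o$ is regular, which is a contradiction.

*Case $a(o),b(o)>0$.* The orbit of $o$ has dimension $n-2$, so it cannot consist of singular points.

*Case $a(o)=0<b(o)$, or the reverse.* Since $|\nabla\log b|$ is bounded near $o$, a tangent cone splits as $Y'\times\mathbb R^p$, where $Y'$ is a cone with an $O(p+1)$-action.

The set $\{a>0\}$ is dense in its regular part. Indeed, $\kappa_a$ is locally bounded there along the sequence, so $|\nabla a|\ge1/2$ wherever $a$ is small. Points with $a>0$ are regular, by the dimension count of the first case.

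A component of $\{a>0\}\subset Y'$ has a Ricci-flat metric $dt^2+t^2(d\theta^2+a(\theta)^2g_{S^p})$, with $a\to0$ at finite ends. Since $p\geq2$, the equations force $a=\sin\theta$ on $(0,\pi)$. So the tangent cone is $\mathbb R^n$.

*Case $a(o)=b(o)=0$.* The group acts on a tangent cone $Y$ and fixes its vertex, so it commutes with dilations. As in the previous case, $\{ab>0\}$ is nonempty and regular. The inequalities $\kappa_a,\kappa_b\ge0$ and $VX\le0$ pass to the limit. Lemma 7 therefore applies to a component of $\{ab>0\}$. Either $Y=\mathbb R^n$, or this component is $\mathcal C$.

We exclude $\mathcal C$ by its instability. By Lemma 5 and (2), away from the diagonal $|V|$ is positive and satisfies $L|V|\le-2(p-1)r^{-2}|V|$. Hence
$$\int|\nabla\varphi|^2\,d\mathrm{vol}_g\ \ge\ 2(p-1)\int r^{-2}\varphi^2\,d\mathrm{vol}_g \tag{10}$$
for test functions supported over $\Sigma'$ away from the diagonal. This inequality is scale invariant.

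Take any $\varphi(\eta,\varrho)$ with compact support in $\mathcal C$, and translate it far in the $\eta$ direction. The corners have at most two limit points in $Y$. By item 2 of Lemma 4, the translated support misses the diagonals of the approximating metrics. So (10) passes to the limit and gives
$$\iint|\nabla\varphi|^2\varrho^m\,d\varrho\,d\eta\ \ge\ 2(m-1)\iint\varphi^2\varrho^{m-2}\,d\varrho\,d\eta .$$
The sharp Hardy constant in this inequality is $(m-1)^2/4$. It is smaller than $2(m-1)$, because $m\le8$. This contradiction completes Step 2. It is the only place where we use $\ell\le5$.

**Step 3: convergence in the conformal gauge.** Away from $O$, the metrics now have uniformly bounded geometry to all orders. So do the totally geodesic fixed surfaces $(\hat\Sigma,h)$.

Write $h=e^{2\psi}h_0$. In isothermal charts for $h$ of uniform size, the identity map to $(\hat\Sigma,h_0)$ is holomorphic and omits a fixed disc about $O$. The Schwarz lemma gives $\psi\ge-C$.

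Now $\Delta_h\psi=e^{-2\psi}-K$ is bounded. Harnack's inequality, starting from $\{|z|=\epsilon_0\}$, gives $\psi\le C$. This equation, together with $\nabla^2a=-aP$ and $\nabla^2b=-bQ$, bounds all derivatives of $\psi,a,b$.

By the strong maximum principle, the limits of $a$ and $b$ are positive on $\{x_1>0\}$ and $\{x_2>0\}$ respectively. The limit satisfies the smoothness conditions of Section 2, and is an admissible solution. ∎

## 6. The second variation and the degree

Fix an invariant cutoff $0\le\chi\le1$, equal to $1$ near $O$ and supported in $\operatorname{int}\Sigma$. Fix an invariant metric $\bar g$ on $M^\circ$ with base conformal to $h_0$. Choose it equal to $g_0$ near the singular orbits, and to $|dz|^2/|z|^2+g_{S^p}+g_{S^p}$ near $O$. Weighted spaces on $M^\circ$ refer to $\bar g$, which has a cylindrical end.

Put $\omega=|z|^{2\beta\chi}$, and let $\bar g_\beta$ be $\bar g$ with its base multiplied by $\omega$.

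An invariant symmetric endomorphism $u$ consists of a base block and two scalars. Let $u^\circ$ be the trace-free part of its base block. Define the following spaces of invariant fields:

- $\mathcal X$: symmetric endomorphisms with $u^\circ=0$ that lie in $C^{3,\alpha}_\delta$ up to a constant on the end;
- $\mathcal Y$: symmetric endomorphisms in $C^{1,\alpha}_\delta$;
- $\mathcal Z$: vector fields in $C^{2,\alpha}_\delta\oplus\mathbb R\,\chi\partial_\tau$, where $\tau=\log|z|$.

Our slice consists of the metrics $g=\bar g_\beta(e^{2u}\cdot,\cdot)$ with $u\in\mathcal X$.

Let $E_g$ be the endomorphism corresponding to $\mathrm{Ric}-\Lambda g-\frac12\operatorname{tr}(\mathrm{Ric}-\Lambda g)\,g$. Let $DZ$ correspond to $\frac12\mathcal L_Zg$. The Bianchi identity says $D^*E_g=0$. Set
$$\Phi(\beta,u,Z)=\omega E_g+\mathcal KZ,\qquad \mathcal KZ=(1-\chi)DZ+\chi(DZ)^\circ .$$
Since $\delta<2\beta_0$, the curvature formulas of Section 2 show that $\Phi:[\beta_0,1]\times\mathcal X\times\mathcal Z\to\mathcal Y$ is smooth.

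**Lemma 9.** *$\Phi=0$ if and only if $Z=0$ and $g$ is a solution.*

*Proof.* Suppose $\Phi=0$. Pair $\omega^{-1}\Phi$ with $DZ$ and integrate. The $E_g$ term vanishes by the Bianchi identity, since the boundary term at $|z|=\epsilon$ is $O(\epsilon^\delta)$. Thus
$$\int\omega^{-1}\big((1-\chi)|DZ|^2+\chi|(DZ)^\circ|^2\big)\,d\mathrm{vol}_g=0 .$$
So $Z$ extends to a conformal vector field on $\hat\Sigma$ that is invariant under the three coordinate reflections. Such a field is zero. Hence $E_g=0$.

The metric is smooth in harmonic coordinates [DK]. So $h,a,b$ are smooth on the totally geodesic surface $\hat\Sigma$, away from the copies of $O$, and therefore smooth in its conformal coordinates. The criterion of Section 2 shows that $g$ is smooth on $M^\circ$. The converse is clear. ∎

Let $E'$ be the linearisation of $E_g$ at a solution. Up to a constant, it is the second variation of the Einstein–Hilbert functional with cosmological term. It is formally self-adjoint, it satisfies $E'D=0$ and $D^*E'=0$, and $E'+DD^*$ is elliptic.

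We also need an elementary fact: *an invariant vector field and its restriction to $\hat\Sigma$ have equivalent $C^{j,\alpha}$ norms.* To see this, treat one sphere factor at a time and subtract the Taylor polynomial at the nearest axis point. By parity, this polynomial lifts to a polynomial field. At distance $d$ from the axis, the $i$-th derivatives of the remainder are $O(d^{j+\alpha-i})$. These scaled bounds, and the corresponding Hölder bound, survive lifting.

**Lemma 10.** *At every solution, the linearisation*
$$\mathcal A(u,Z)=\omega E'u+\mathcal KZ$$
*has finite-dimensional kernel and closed range. At $g_0$ it is an isomorphism.*

*Proof.* Put $f=\mathcal A(u,Z)$. Call a quantity *controlled* if it is bounded by $C\|f\|$ plus a compact seminorm of $(u,Z)$. For the first claim it suffices to control $(u,Z)$.

*The field $Z$ on compact sets.* We have
$$D^*\omega^{-1}\mathcal KZ=D^*\omega^{-1}f. \tag{11}$$
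Near the singular orbits this operator is $D^*D$. Over $\Sigma'$ it is an elliptic system on the surface, since $Z\mapsto(DZ)^\circ$ already has injective symbol. So $Z$ is controlled in $C^{2,\alpha}$ on compact sets, and $E'u$ is controlled in $C^{1,\alpha}$ there.

*The interior and the end.* By (1) and (2), the three scalar components of $E'u$ determine the flat Laplacians of the three scalar components of $u$, up to lower-order terms. This controls $u$ on compact subsets of $\Sigma'$.

On the end, $\mathcal KZ$ has no scalar components, and the lower-order terms have decaying coefficients in cylindrical coordinates. Since $\delta\notin\mathbb Z$, the estimate for the flat cylinder Laplacian controls $u$ there. The trace-free component of the equation is then a Cauchy–Riemann equation for $Z$, which controls $Z$ on the end.

*Near the singular orbits.* Cut $u$ off away from $O$. A parametrix for $D^*D$, followed by averaging, gives $u=u_1+DW$ with $W$ invariant. Here $D^*u_1$ and the lower norms of $W$ are controlled.

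Since $E'u_1=E'u$, ellipticity of $E'+DD^*$ controls $u_1$ in $C^{3,\alpha}$. On $\hat\Sigma$ we have $(DW)^\circ=-u_1^\circ$. This Cauchy–Riemann equation controls $W$ in $C^{4,\alpha}$, and hence $u$ in $C^{3,\alpha}$. The first claim follows.

Now let $g=g_0$ and $\beta=1$. Fix $\sigma>1$ with $\sigma(2-\delta)<2$. Then $\mathcal X\subset W^{2,\sigma}(S^n)$ and $\omega^{-1}\mathcal Y\subset L^\sigma(S^n)$.

If $D^*u=0$ and $E'u=0$ on the round sphere, then $(\Delta_{g_0}+n-1)\operatorname{tr}u=0$. So $\operatorname{tr}u=0$, then $(\nabla^*\nabla+2)u=0$, and so $u=0$. By ellipticity and self-adjointness, $E'$ maps $W^{2,\sigma}$ onto the divergence-free tensors in $L^\sigma$, with kernel $\operatorname{im}D$.

*Injectivity.* If $\mathcal A(u,Z)=0$, the integration in Lemma 9 gives $Z=0$. Then $u=DW$ with $W$ invariant. Since $u^\circ=0$, the field $W$ is conformal on $\hat\Sigma$, and hence zero.

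*Surjectivity.* The operator $\omega D^*\omega^{-1}\mathcal K$ is elliptic and formally self-adjoint. On the end it is asymptotic to a multiple of the flat Laplacian, whose only invariant constant mode is $\partial_\tau$.

By the index theory for cylindrical ends [LM], its index changes by $2$ across weight zero. Self-adjointness then gives index $-1$ on $C^{2,\alpha}_\delta$, and so index $0$ on $\mathcal Z$. It is injective by the integration in Lemma 9. Thus, given $f\in\mathcal Y$, we can solve (11).

The tensor $f_1=\omega^{-1}(f-\mathcal KZ)$ is divergence-free on $M^\circ$. It is also weakly divergence-free on $S^n$: invariant test fields vanish over $O$, so cutting off at $|z|=\epsilon$ costs $O(\epsilon^\delta)$.

Solve $E'u_1=f_1$ with $u_1$ invariant and $D^*u_1=0$. Then solve $(DW)^\circ=-u_1^\circ$ invariantly on $\hat\Sigma$. This is possible because $S^2$ has no holomorphic quadratic differentials.

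The tensor $u=u_1+DW$ satisfies $u^\circ=0$ and $E'u=f_1$. Near $O$, its components lie in $W^{2,\sigma}$ and solve the Laplace system above with right side in $C^{1,\alpha}_{\delta-2}$. Thus $u\in\mathcal X$, and $\mathcal A(u,Z)=f$. ∎

**Proposition 11.** *There is an admissible solution with $\beta=\beta_0$.*

*Proof.* By Propositions 6 and 8, the admissible solutions form a compact open subset of $\Phi^{-1}(0)$. The semi-Fredholm index of $\mathcal A$ is locally constant. So the subset $\mathcal N$ where the index is zero is also compact and open.

Fredholm maps are locally proper. Hence $\mathcal N$ has a neighbourhood on whose closure $\Phi$ is proper, is Fredholm of index zero for each fixed $\beta$, and has no other zeros. Smale's mod 2 degree [S] of $\Phi(\beta,\cdot)$ on this neighbourhood is independent of $\beta$.

At $\beta=1$ the only zero is $g_0$, by Lemma 5, and it is nondegenerate by Lemma 10. So the degree is $1$, and there is a zero at $\beta_0$. ∎

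## 7. Proof of Theorem A and Corollary B

Let $N=k+1$, and take an admissible solution with $\beta=1/N$. Pull it back by $z=\zeta^N$. By Lemma 1, this gives a smooth Einstein metric on a closed manifold $M_N$. Its orbit space is a $2N$-gon, and the two spheres collapse over alternate edges.

**Topology.** The square gives $M_2=S^\ell\times S^\ell$. Cutting a corner off the polygon removes a standard ball from $M_N$. Gluing a $2N$-gon to a square along such cuts produces a $(2N+2)$-gon, so $M_{N+1}=M_N\#M_2$. Hence $M_N$ is diffeomorphic to $\#_k(S^\ell\times S^\ell)$.

**Volume.** The functions $a,b$ are $1$-Lipschitz and exceed $r_*$ at the centre of the polygon. So the base disc of radius $r_*/2$ about the centre lies in the interior, and $a,b\ge r_*/2$ on it.

Since $K\le1$, this disc contains no point conjugate to the centre. It contains no geodesic loop based at the centre, because $r$ strictly decreases along geodesics leaving it. The exponential map is therefore injective up to radius $r_*/2$. Area comparison gives
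$$\mathrm{Vol}(M_N)\ \ge\ 2\pi\Big(1-\cos\frac{r_*}2\Big)\Big(\frac{r_*}2\Big)^{2p}\,\mathrm{Vol}(S^p)^2 .$$
This bound is independent of $N$, which proves Theorem A.

For Corollary B, take $\ell=3$, so that $b_3=2k$. For $n\ge8$, take the product with a round $S^{n-6}$ of the same Einstein constant, and rescale. The diameter bound is Myers' theorem. ∎
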